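\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exm}[thm]{Example}

\newcommand{\A}{{\mathcal A}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title[Nonresonance up to bounded error]
{Nonresonance up to bounded error for local systems on arrangement complements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a nontrivial irreducible local system on the complement
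of a complex hyperplane arrangement either comes from a pencil of
hyperplanes, or has first Betti number bounded in terms of its rank
alone. Nothing is assumed about the arrangement or the local
monodromy. This determines the first Betti number of every finite
cover of the complement, up to an error bounded in terms of the degree
of the cover.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Let $\A$ be a set of $d$ hyperplanes in $\bP^n$, where $n\ge2$, and
let $\LL$ be a complex local system of rank $r$ on the complement
$M(\A)$. One calls $\LL$ \emph{nonresonant} if $H^k(M(\A),\LL)=0$ for
$k<n$. Criteria for nonresonance are due to Kohno \cite{Ko}, to
Esnault, Schechtman, and Viehweg \cite{ESV}, to Schechtman, Terao, and
Varchenko \cite{STV}, to Libgober \cite{Li}, to Cohen, Dimca, and
Orlik \cite{CDO}, and recently to Xie \cite{Xie}. The criterion of
\cite{CDO}, valid in every rank, asks that $1$ not be an eigenvalue of
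the monodromy about any dense edge contained in one fixed hyperplane.

All of these criteria restrict the local monodromy. Many natural local
systems violate them, for instance those in which the loops about the
hyperplanes act by reflections. How far from nonresonant can a local
system be? In higher rank, the general upper bounds known to us grow
with $d$, see \cite{LMW}. In rank one, the results of Libgober,
Pereira, and Yuzvinsky \cite{LY,PY,Yu} give $\dim H^1\le2$ at a
general point of each nonlocal component of the characteristic variety
through the trivial character. Xie, Yu, and Zheng \cite{XYZ} recently
showed that, for nonconcurrent lines, the monodromy eigenvalues on the
first cohomology of the Milnor fiber have order at most five.

In this note, we answer the question in degree one, for all
arrangements and in all ranks. The \emph{support} of $\LL$ is the set
of hyperplanes about which $\LL$ has nontrivial monodromy. For an edge
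$X$ of $\A$, write $\A_X$ for the set of hyperplanes containing $X$.

\begin{thm} \label{thm:main}
For each $r\ge1$ there is a constant $C(r)$ with the following
property. Let $\A$ be any hyperplane arrangement, and let $\LL$ be a
nontrivial irreducible local system of rank $r$ on $M(\A)$. If the
support of $\LL$ lies in $\A_X$ for an edge $X$ of codimension two,
then $\dim H^1(M(\A),\LL)=r(|\A_X|-2)$. In all other cases,
\[
\dim H^1(M(\A),\LL)\le C(r).
\]
\end{thm}

The first case is elementary, and the content of the theorem is that
it is the only source of large first cohomology. For line
arrangements, the Euler characteristic then gives all Betti numbers of
$\LL$ up to a bounded error. Our constant $C(r)$ is not effective, and
we do not decide the old question of whether, in rank one,
$\dim H^1(M(\A),\LL)$ is exactly determined by the intersection
lattice.

The proof has two parts. First, we apply Mochizuki's
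Bogomolov--Gieseker inequality for filtered local systems \cite{Mo} to
the universal extension of $\LL$. This bounds $\dim H^1$, provided the
monodromies of the hyperplanes interact at enough edges. Second, we
show that they always do. This is the main point. It uses the same
inequality, applied to spaces of polynomial functions on conjugacy
classes, and an induction on $r$.

Several of the underlying ideas are borrowed. Applying Bogomolov's
inequality to an extension is familiar from Reider's work \cite{Re}.
Panov \cite{Pa} applied the parabolic version to line arrangements.
For constant local systems, our basic inequality is closely related to
the rank bounds for design matrices of \cite{BDWY}. The use of the
Hodge index theorem on covers to control complements of curves is
found in Nori's paper \cite{No}, and it is combined with Hirzebruch's
inequality in \cite{XYZ}.

The note is organized as follows. The basic inequality is established
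in Section \ref{sec:ineq}, and the two counting results that we need
in Section \ref{sec:count}. Theorem \ref{thm:main} is proved in
Section \ref{sec:proof}. In Section \ref{sec:special}, we obtain the
explicit bound $\dim H^1<8r$ when no hyperplane has monodromy with
eigenvalue $1$. Finite covers are treated in Section \ref{sec:covers},
and limits to further generalization in Section \ref{sec:gen}.

\section{An inequality for filtered local systems}
\label{sec:ineq}

A generic plane section preserves the fundamental group of the
complement \cite{HL} and the edges of codimension two. So, until
Section \ref{sec:special}, $\A$ is a line arrangement in $\bP^2$. Its
intersection points are called \emph{vertices}. We identify local
systems with modules over $\pi=\pi_1(M(\A))$.

For $a\in\A$, remove the vertices from $a$, and let $\pi_a\subseteq\pi$
be the image of the fundamental group of a punctured tubular
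neighborhood of what remains. The meridian $g_a$ is central in
$\pi_a$. For a vertex $p$ of multiplicity $\mu$, let
$\pi_p\subseteq\pi$ be the image of the local fundamental group. It is
generated by meridians $g_1,\dots,g_\mu$ of the lines through $p$,
whose product is central in $\pi_p$. These subgroups are defined up to
conjugacy. When working at $p$, we use the meridians $g_i$. Given a
local system, put
\[
N_a=g_a-1,\qquad U_a=\im N_a,\qquad u_a=\dim U_a.
\]

\subsection*{Filtrations}
A filtration $F$ of a finite-dimensional vector space $R$ is
decreasing and indexed by real numbers, the weights. For a subquotient
$W$ of $R$, put $\deg_FW=\sum_t t\dim\gr_F^tW$. For two filtrations,
put
\[
\ip{F}{\Phi}=\sum_{s,t}st\,\dim\gr_F^s\gr_\Phi^tR,\qquad
\|F\|^2=\ip FF.
\]
Any two filtrations have a common splitting, so this pairing is
symmetric and satisfies the Cauchy--Schwarz inequality. If $\Phi$ has
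steps $\Phi_1\subset\dots\subset\Phi_l=R$ and weights
$t_1>\dots>t_l$, then
\begin{equation} \label{eqn:abel}
\ip F\Phi=\sum_{j<l}(t_j-t_{j+1})\deg_F\Phi_j+t_l\deg_FR.
\end{equation}
For a subspace $U$ and $t>0$, let $t[U]$ be the filtration with weight
$t$ on $U$ and weight $0$ on $R/U$. Note that
$\ip{[U]}{[U']}=\dim U\cap U'$.

Suppose that a group acts on $R$, and that $(F_i)$ is a finite family
of filtrations, not necessarily invariant. Define the degree of a
subquotient by $\deg=\sum_i\deg_{F_i}$, and its slope by $\deg/\dim$.
Then $R$ has a Harder--Narasimhan filtration $\Psi$ by submodules,
whose graded pieces $R_j$ are semistable, with decreasing slopes. Take
these slopes as the weights of $\Psi$, and set
\[
e=\|\Psi\|^2=\sum_j\frac{(\deg R_j)^2}{\dim R_j}.
\]

\begin{lem} \label{lem:energy}
With this notation, the following hold.
\begin{enumerate}
\item[(a)] The number $e$ is the maximum of
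$2\sum_i\ip{F_i}\Phi-\|\Phi\|^2$ over all invariant filtrations
$\Phi$. The maximum is attained at $\Psi$.
\item[(b)] The number $\sqrt e$ is subadditive under unions of
families, and $\sqrt e\le\sum_i\|F_i\|$.
\item[(c)] If every $F_i$ is invariant, then
$e\ge\sum_{i,j}\ip{F_i}{F_j}$.
\end{enumerate}
\end{lem}
\begin{proof}
Since the $R_j$ are semistable, $\deg W\le\deg_\Psi W$ for every
submodule $W$, with equality for the steps of $\Psi$. By
\eqref{eqn:abel}, every invariant $\Phi$ satisfies
\[
\sum_i\ip{F_i}\Phi\le\ip\Psi\Phi\le\sqrt e\,\|\Phi\|,
\]
with equality for $\Phi=\Psi$. This gives (a). It also shows that
$\sqrt e$ is the maximum of $\sum_i\ip{F_i}\Phi$ over invariant $\Phi$
with $\|\Phi\|\le1$, which gives (b). For (c), take $\Phi=F_j$ in the
first inequality and sum over $j$.
\end{proof}

Now let $R$ be a local system on $M(\A)$, with a $\pi_a$-invariant
filtration $F_a$ for each $a\in\A$. Let $e(R)$ be the number $e$ for
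the group $\pi$ and the family of all $F_a$. For a vertex $p$, let
$e_p$ be the number $e$ for the group $\pi_p$ and the family
$(F_a)_{a\ni p}$. Define the \emph{excess} at $p$ by
\[
\eps_p=e_p-\sum_{a\ni p}\|F_a\|^2.
\]

\begin{prop} \label{prop:BG}
We have $\sum_a\|F_a\|^2+\sum_p\eps_p\le e(R)$.
\end{prop}
\begin{proof}
We use the following theorem of Mochizuki \cite[Section 6]{Mo}. Let
$Z$ be a smooth projective surface with an ample class $H'$, and let
$\sum D_i$ be a simple normal crossing divisor. Consider a local
system on the complement, with a filtration $F_i$ by local subsystems
near each $D_i$. Put
\[
c_1=\sum_i(\deg F_i)D_i,\qquad
2\ch_2=\sum_i\|F_i\|^2D_i^2+
\sum_{i\ne j}\ \sum_{x\in D_i\cap D_j}\ip{F_i}{F_j}_x.
\]
If the local system is stable for the slope
$c_1\cdot H'/\mathrm{rank}$, then $2\ch_2\le c_1^2/\mathrm{rank}$.

Let $Z$ be the blow-up of $\bP^2$ at all vertices. Along the
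exceptional curve over $p$, use the Harder--Narasimhan filtration for
$\pi_p$. This curve has self-intersection $-1$, and the proper
transform of a line with $v$ vertices has self-intersection $1-v$. By
Lemma \ref{lem:energy}(a), $2\ch_2(R)$ is the left side of the
asserted inequality.

Filter $R$ by local subsystems whose graded pieces $R_j$ are stable
for $H'$, with nonincreasing slopes. Passing to graded pieces
preserves $\|F_i\|^2$. It does not decrease the dimension of the
intersection of two subspaces, so by \eqref{eqn:abel} it does not
decrease the pairings at the crossings. Mochizuki's theorem and the
Hodge index theorem give
\[
2\ch_2(R)\le\sum_j2\ch_2(R_j)\le
\sum_j\frac{(c_1(R_j)\cdot H')^2}{(H')^2\dim R_j}.
\]
Let $H'$ tend to the class of a general line through rational ample
classes. There are only finitely many possible lists
$(c_1(R_j),\dim R_j)_j$, so we may assume that the list is constant.
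In the limit, $2\ch_2(R)\le\sum_j(\deg R_j)^2/\dim R_j$, and the
slopes $\deg R_j/\dim R_j$ are nonincreasing. Use these slopes as the
weights of an invariant filtration $\Phi$. The last sum then equals
$2\sum_a\ip{F_a}\Phi-\|\Phi\|^2$, which is at most $e(R)$.
\end{proof}

\subsection*{Linked vertices}
Call a vertex \emph{linked} for $R$ if $N_aN_b\ne0$ for two distinct
lines $a,b$ through it. At an unlinked vertex $p$ the meridians
commute on $R$, so $\pi_p$ acts through an abelian group. It follows
that the notion does not depend on the choice of meridians, and is
unaffected by adding lines with trivial monodromy. The local systems
$R$ and $R^*$ have the same linked vertices. A vertex linked for a
quotient of $R$ is linked for $R$.

\begin{lem} \label{lem:local}
Let $p$ be a vertex, and let $I$ be a set of lines through $p$ which
omits at most one of them. Then $U_I=\sum_{a\in I}U_a$ is
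$\pi_p$-invariant. More precisely, if $a\ne b$ pass through $p$, then
\[
N_aU_b\subseteq\sum_{c\ni p,\ c\ne a}U_c.
\]
If $p$ is linked, the sum $\sum_{a\ni p}U_a$ is not direct.
\end{lem}
\begin{proof}
The central element $z=g_1\cdots g_\mu$ is unchanged by a cyclic
permutation of its factors, so we may assume that $a$ is the last
line. We have
\[
z-1=N_\mu+\sum_{l<\mu}N_l\,g_{l+1}\cdots g_\mu,
\]
and $z-1$ preserves $U_b$. This proves the displayed inclusion, and
the other two assertions follow from it.
\end{proof}

Suppose that, among the lines through $p$, we have $F_a=[U_a]$ for
$a\in I$ and $F_a=0$ for $a\notin I$. Put $u=\sum_{a\in I}u_a$. If
$u=0$, then $\eps_p=0$. Otherwise, Lemma \ref{lem:energy}(a) with
$\Phi=(u/\dim U_I)[U_I]$ gives
\begin{equation} \label{eqn:excess}
\eps_p\ge\frac{u^2}{\dim U_I}-u\ge u-\dim U_I\ge0.
\end{equation}

\section{Two counting results}
\label{sec:count}

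Let $\LL$ be a nontrivial irreducible local system with support $\B$.
It extends to $M(\B)$, and $|\B|\ge2$. Call a line $\ell\notin\B$ of
$\bP^2$ \emph{special} if $\LL$ has a nonzero section over
$\ell\cap M(\B)$.

\begin{lem} \label{lem:special}
If the lines of $\B$ are concurrent, every special line passes through
their common point. Otherwise, every special line contains at least
two vertices of $\B$.
\end{lem}
\begin{proof}
Let $\ell$ be special and contain at most one vertex of $\B$. Let $q$
be that vertex, or a point of $\ell\cap M(\B)$ if there is none.
Projection from $q$ fibers a Zariski open subset of $M(\B)$, and one
fiber is $\ell\cap M(\B)\setminus\{q\}$. So the fundamental group of
this fiber has normal image in $\pi_1(M(\B))$. Its invariants form a
nonzero submodule of $\LL$, hence all of $\LL$. Therefore every line
of $\B$ passes through $q$. Both assertions follow.
\end{proof}

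Assume now that $\B$ is not concurrent. Choose a vertex $p_0$ of $\B$
of maximal multiplicity $m$. Call the lines of $\bP^2$ through $p_0$
\emph{vertical}, and all others \emph{horizontal}. Let $k\ge1$ be the
number of horizontal lines in $\B$. A \emph{core} is a subset
$\B_0\subseteq\B$ containing these $k$ lines. At each vertex
$p\ne p_0$, a core omits at most one line. Let $\lambda(\B_0)$ be the
number of linked vertices $p\ne p_0$ of $\B$ at which it omits none.

\begin{prop} \label{prop:linked}
For each $r$ there is $\delta>0$ such that every irreducible local
system of rank $r$ with nonconcurrent support has a core $\B_0$ with
\[
|\B_0|\le k/\delta\qquad\text{and}\qquad k+\lambda(\B_0)\ge\delta k^2.
\]
\end{prop}

\begin{prop} \label{prop:special}
For each $r$ there is $C$ such that every irreducible local system of
rank $r$ with nonconcurrent support has at most $Ck$ special lines.
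\end{prop}

We prove these together, by induction on $r$. We use the complex
Szemer\'edi--Trotter theorem \cite{To,Za}: given $\nu$ lines in
$\bP^2$ and $j\ge2$, the number of points on at least $j$ of them is
$O(\nu^2/j^3+\nu/j)$. We also use the dual statement.

\subsection*{Sequences of local systems}
Both proofs study a sequence of counterexamples. Fix a nonprincipal
ultrafilter on the set of indices. Limits and the symbol $o(\cdot)$
refer to this ultrafilter, and assertions are meant for almost all
indices. The index is suppressed from the notation.

Suppose given, for each index, the following data: an arrangement
$\A$; an irreducible local system $\LL$ of rank $r$, with monodromy
group $G\subseteq\GL_r(\C)$; subsets $P,P'\subseteq\A$ of the same
size $\nu\to\infty$, with $P$ contained in the support of $\LL$; a
nonzero $\pi_b$-invariant subspace $Y_b\subseteq\C^r$ for each
$b\in P'$; and a set of vertices, called \emph{good}. Put $Y_a=0$ for
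$a\notin P'$. The \emph{label} of a line $a$ is $\xi_a=(N_a,Y_a)$. It
is fixed by $\pi_a$, and defined up to the action of $G$.

A \emph{good pair} is an ordered pair of distinct lines of $P\cup P'$
which meet at a good vertex. The \emph{density} of a set of lines is
the limit of its size divided by $\nu$. For a set of pairs, divide by
$\nu^2$. For $a\in P\cup P'$, let $\beta(a)$ be the number of vertices
on $a$ which are not good, not counting double points whose other line
lies outside $P\cup P'$. We assume:
\begin{enumerate}
\item[(H1)] If $p$ is good, $\pi_p$ fixes the labels of the lines
through $p$. Moreover, $N_aY_b=0$ for every good pair
$(a,b)\in P\times P'$.
\item[(H2)] We have $\beta(a)\le3\nu$ for all $a\in P\cup P'$, and
$\sum_{a\in P}\beta(a)=o(\nu^2)$.
\item[(H3)] If $S\subseteq P$ has positive density, so do the good
pairs in $S\times P'$.
\end{enumerate}

\begin{lem} \label{lem:key}
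Under these hypotheses, there is a subset $S\subseteq P$ such that the
good pairs in $S\times S$ have positive density.

If moreover $P=P'$ and $Y_b=U_b$ for all $b\in P'$, then $S$ may be
chosen together with a transitive action of $\pi$ on a set $\Lambda$,
with $2\le|\Lambda|\le r$, such that $\pi_a$ fixes a point of
$\Lambda$ for each $a\in S$, and only $o(\nu)$ lines of $P$ have
meridians acting nontrivially on $\Lambda$.
\end{lem}

\begin{proof}
Let $R$ be a $G$-module. For each $a\in P\cup P'$, let $F_a$ be a
filtration of $R$ which is a $G$-equivariant function of the label of
$a$. Put $F_a=0$ for the other lines. Apply Lemma \ref{lem:energy}(c)
at the good vertices and at the double points not counted by $\beta$.
Use $e_p\ge0$ at all other vertices. Proposition \ref{prop:BG} gives
\begin{equation} \label{eqn:good}
\sum_{(a,b)\text{ good}}\ip{F_a}{F_b}\le
e(R)+\sum_a\beta(a)\|F_a\|^2.
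\end{equation}

\emph{Step 1: a minimal variety.} Let $K$ be the ultrapower of $\C$,
an algebraically closed field. Write $G\subseteq\GL_r(K)$ also for the
ultraproduct of the monodromy groups. It acts on $\End(K^r)$ by
conjugation. A subvariety of $\End(K^r)$, or a subspace of a
finite-dimensional $K$-vector space, is given by finitely many
elements of $K$. It is therefore represented by a sequence of complex
objects, which share its first order properties by \L o\'s's theorem.
We denote these by the same letter.

By the Noetherian property, there is a minimal $G$-stable Zariski
closed set $\Omega\subseteq\End(K^r)$ such that
$S=\{a\in P:N_a\in\Omega\}$ has positive density. Minimality says:
\begin{enumerate}
\item[$(*)$] A proper $G$-stable closed subset of $\Omega$ contains
$N_a$ for only $o(\nu)$ lines $a\in S$.
\end{enumerate}
Hence $G$ acts transitively on the set $\Sigma$ of irreducible
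components of $\Omega$. After deleting $o(\nu)$ lines from $S$, each
$N_a$ with $a\in S$ lies in a unique component $\sigma(a)$. Let
$\Gamma$ be the image of $G$ in the permutation group of $\Sigma$, and
let $G_0$ be the kernel. By \L o\'s's theorem, these make sense for
almost every index as well.

\emph{Step 2: the good pairs $(a,b)\in S\times P'$ with
$\sigma(a)Y_b\ne0$ have density zero.} Here $\sigma Y=0$ means that
$xY=0$ for all $x\in\sigma$. If $\dim\Omega=0$, the claim is part of
(H1). Suppose that $\dim\Omega>0$ and that the claim fails. By
splitting the lines at random, we find disjoint sets $S_1\subseteq S$
and $P_1\subseteq P'$ such that $S_1\times P_1$ contains at least
$\eta\nu^2$ such pairs, for a fixed $\eta>0$. In particular,
$|S_1|\ge\eta\nu$.

Fix an integer $t\ge1$. Let $R$ be the dual of the space of functions
on $\Omega$ given by polynomials of degree at most $t$. It is spanned
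by the evaluations $\ev(x)$, $x\in\Omega$. Let $\varphi(t)$ be the
dimension of the corresponding space of functions on one component,
and put
\[
D=\dim R\ge\varphi(t),\qquad z=|\Sigma|\,(\varphi(t)-\varphi(t-1))>0.
\]
Since $\varphi$ is eventually a polynomial, $D/z\to\infty$ as
$t\to\infty$.

For a subspace $Y$, let $Z(Y)\subseteq R$ be spanned by all $\ev(x)$
such that $xY=0$ and $x$ lies in a component $\sigma$ with
$\sigma Y\ne0$. For such a component, there is a linear form $f$,
nonzero on $\sigma$, which vanishes whenever $xY=0$. Multiplication by
$f$ is injective on the coordinate ring of $\sigma$, and its image is
annihilated by the evaluations in question. Therefore
$\dim Z(Y)\le z$. Put
\[
F_a=D^{1/2}\,[\operatorname{span}\ev(N_a)]\quad(a\in S_1),\qquad
F_b=z^{-1/2}\,[Z(Y_b)]\quad(b\in P_1),
\]
and use the zero filtration for all other lines.

By $(*)$, a sequence of proper submodules of $R$ contains $\ev(N_a)$
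for only $o(\nu)$ lines $a\in S_1$. So $R$ is semistable for the
family $(F_a)_{a\in S_1}$, and this family has $e=|S_1|^2\le\nu^2$.
Since $\|F_b\|\le1$ for $b\in P_1$, Lemma \ref{lem:energy}(b) gives
$e(R)\le4\nu^2$. All terms on the left of \eqref{eqn:good} are
nonnegative, and each of our $\eta\nu^2$ pairs has
$\ev(N_a)\in Z(Y_b)$. Using (H2), we obtain $\eta\sqrt{D/z}\le4+3$.
This is false for large $t$.

\emph{Step 3: a quadratic form.} Consider uniformly bounded families
$f=(f_a)_{a\in P\cup P'}$, where $f_a$ is a $G_0$-invariant real
function on the orbit of $\xi_a$. Define
\begin{align*}
\deg f&=\lim\frac1{\nu|\Gamma|}\sum_a\sum_{\gamma\in\Gamma}
f_a(\gamma\xi_a),\\
Q(f,f')&=\lim\frac1{\nu^2|\Gamma|}\sum_{(a,b)\text{ good}}\
\sum_{\gamma\in\Gamma}f_a(\gamma\xi_a)f'_b(\gamma\xi_b).
\end{align*}
In the second sum, both labels are taken at the vertex $a\cap b$. The
form $Q$ is symmetric and bilinear, and is nonnegative on pairs of
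nonnegative families.

Filter the regular representation $R=\C[\Gamma]$ by giving the basis
vector $\gamma$ the weight $f_a(\gamma^{-1}\xi_a)$. The orthogonal
projection onto a submodule $W$ has constant diagonal
$\dim W/|\Gamma|$. Taking its trace against the projection onto a
coordinate subspace $U$ gives
$\dim W\cap U\le\dim W\dim U/|\Gamma|$. Thus $R$ is semistable, and
\eqref{eqn:good} and (H2) give
\begin{equation} \label{eqn:index}
Q(f,f)\le(\deg f)^2+3\sup_{a\notin P}|f_a|^2.
\end{equation}
The last term is absent if $P=P'$.

For $\sigma\in\Sigma$, let $\chi_\sigma$ be the indicator of the
condition $N\in\sigma$ on the labels $(N,Y)$ of lines in $S$, and zero
for other lines. All $\chi_\sigma$ have the same positive degree.
Applying \eqref{eqn:index} to $s(\chi_\sigma-\chi_\tau)+f$ and letting
$s\to\pm\infty$, we find:
\begin{enumerate}
\item[$(**)$] If $Q(\chi_\sigma-\chi_\tau,\chi_\sigma-\chi_\tau)=0$,
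then $Q(\chi_\sigma,f)=Q(\chi_\tau,f)$ for all $f$.
\end{enumerate}

Suppose that $Q(\chi_\sigma,\chi_\tau)=0$ for all $\sigma,\tau$. Let
$y_\tau$ be the indicator of the condition $\tau Y\ne0$ on the labels
of lines in $P'$. Step 2 gives $Q(\chi_\tau,y_\tau)=0$, so $(**)$
gives $Q(\chi_\sigma,y_\tau)=0$ for all $\sigma,\tau$. Now $\Omega$
contains all conjugates of a nonzero matrix $N_a$, and their common
kernel is zero because $\LL$ is irreducible. So
$\sum_\tau y_\tau\ge1$ on $P'$, and we have contradicted (H3). Hence
some $Q(\chi_\sigma,\chi_\tau)$ is positive. This proves the first
assertion of the lemma.

\emph{Step 4: the set $\Lambda$.} Assume now that $P=P'$ and
$Y_b=U_b$. Write $\sigma\tau=0$ if $xy=0$ for all $x\in\sigma$ and
$y\in\tau$. If $\sigma\tau\ne0$, the set $\{y\in\tau:\sigma y=0\}$ is
a proper closed subset of $\tau$, stable under $G_0$. Its
$G$-translates form a proper closed subset of $\Omega$. By Step 2 and
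$(*)$,
\begin{equation} \label{eqn:orth}
\sigma\tau\ne0\quad\Longrightarrow\quad Q(\chi_\sigma,\chi_\tau)=0.
\end{equation}

We claim that $\sigma\sigma\ne0$. Otherwise, the sum $U$ of the images
of the elements of $\sigma$ is a $G_0$-submodule annihilated by
$\sigma$. By Clifford's theorem, it has a $G_0$-stable complement
$U'$. Take a conjugate $N\in\sigma$ of some $N_a$ with $a\in S$. Then
$N^2=0$, so $1+|\Gamma|N=(1+N)^{|\Gamma|}$ lies in $G_0$. Hence
$NU'\subseteq U\cap U'=0$. So $N=0$, which is impossible since $a$
lies in the support.

Declare $\sigma\sim\tau$ if $Q(\chi_\sigma,\chi_\tau)=0$. This
relation is symmetric and $G$-invariant. It is reflexive by
\eqref{eqn:orth}, and therefore transitive by $(**)$. Let $\Lambda$ be
the set of classes. By Step 3, $|\Lambda|\ge2$. In each class
$\alpha$, choose $x_\alpha,y_\alpha$ in one component and a vector
$v_\alpha$ with $x_\alpha y_\alpha v_\alpha\ne0$. By \eqref{eqn:orth},
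$x_\alpha y_{\alpha'}=0$ for $\alpha\ne\alpha'$. So the vectors
$y_\alpha v_\alpha$ are linearly independent, and $|\Lambda|\le r$.
For $a\in S$, the group $\pi_a$ fixes $N_a$, hence the class of
$\sigma(a)$.

Finally, suppose that the lines whose meridians act nontrivially on
$\Lambda$ have positive density. Then there are classes
$\alpha\ne\alpha'$ such that the indicator $y$ of the condition
$(1+N)\alpha=\alpha'$ has positive degree. Take $\sigma\in\alpha$ and
$\tau\in\alpha'$, and put $x=\chi_\sigma+\chi_\tau$. Then $Q(x,x)>0$.
A permutation sending $\alpha$ to $\alpha'$ fixes neither class. On
the other hand, for a good pair $(a,b)$ with $a\in S$, the meridian
$g_b$ fixes $\sigma(a)$ by (H1). Thus $Q(x,y)=0$. Choose $s$ so that
$f=x-sy$ has degree zero. Then $Q(f,f)=Q(x,x)+s^2Q(y,y)>0$, contrary
to \eqref{eqn:index}.
\end{proof}

\subsection*{The induction}
Assume that Proposition \ref{prop:special} holds in all ranks less
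than $r$. For $r=1$, this assumption is empty.

\begin{proof}[Proof of Proposition \ref{prop:linked} in rank $r$]
Suppose that for each $i$ there is a counterexample with $\delta=1/i$,
and take $\A=\B$. The smallest core shows that $k\to\infty$. There are
two cases.

\emph{Case 1: $m/k\to\infty$.} Every core with $k$ vertical lines has
$\lambda(\B_0)<k^2/i$. By averaging, the vertical lines of $\B$ carry
$o(km)$ linked double points in all. At most $k^2=o(km)$ pairs
consisting of a vertical and a horizontal line of $\B$ meet at a
vertex which is not a double point. Let $\nu=k$, let $P'$ be the set
of horizontal lines of $\B$, and put $Y_b=U_b$ for $b\in P'$. We can
choose a set $P$ of $k$ vertical lines of $\B$ such that all but
$o(k^2)$ pairs in $P\times P'$ meet at unlinked double points. Declare
these points good. Then (H1)--(H3) hold. But two lines of $P$ meet
only at $p_0$, which is not good. This contradicts Lemma
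\ref{lem:key}.

\emph{Case 2: $m/k$ has a finite limit.} Let $P=P'=\B$, $\nu=|\B|$,
and $Y_b=U_b$. The core $\B$ shows that there are $o(\nu^2)$ linked
vertices. Every vertex misses at least $k\ge c\nu$ lines of $\B$, for
a fixed $c>0$. Call a vertex good if it is unlinked and has
multiplicity at most $\sqrt\nu$. Then (H1) holds.

Fix $J\ge2$. By counting pairs of lines, the vertices of multiplicity
greater than $J$ have total multiplicity at most $\nu^2/J$. So
$\sum\beta(a)\le\nu^2/J+o(\nu^2)$. Since $J$ is arbitrary, (H2)
follows.

By the Szemer\'edi--Trotter theorem, summed over dyadic ranges,
$O(\nu^2/J)$ pairs of lines meet at vertices of multiplicity between
$J$ and $\nu/J$. There are $O(J)$ vertices of multiplicity greater
than $\nu/J$, and all but $O(J^2)$ lines contain at most one of them.
So, if $S\subseteq\B$ has density $s>0$, the pairs in $S\times\B$
which meet at vertices of multiplicity at most $J$ have density at
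least $sc-O(1/J)$. This is positive for large $J$. Only $o(\nu^2)$ of
these pairs meet at linked vertices, so (H3) holds.

Take $S$ and $\Lambda$ from Lemma \ref{lem:key}. Let $W$ be a
nontrivial irreducible summand of the permutation module
$\C[\Lambda]$. Its rank is less than $r$, and its support $\B'$ has
$o(\nu)$ lines. Each basis vector generates $\C[\Lambda]$, so has
nonzero projection to $W$. For $a\in S$, one such vector is fixed by
$\pi_a$. Hence every line of $S\setminus\B'$ is special for $W$.

If $\B'$ is not concurrent, the inductive hypothesis gives
$|S\setminus\B'|=O(|\B'|)=o(\nu)$. If $\B'$ is concurrent, then so is
$S\setminus\B'$ by Lemma \ref{lem:special}, and its common point has
too large a multiplicity to be good. Either way, the good pairs in
$S\times S$ have density zero, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:special} in rank $r$]
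Take $\delta$ and $\B_0$ from Proposition \ref{prop:linked}, and put
$\theta=\delta^2/(4r)$. For each special line $a$, let $Y_a$ be
spanned by a nonzero section of $\LL$ over $a\cap M(\B)$. Call $a$
\emph{poor} if it contains at most $\theta k$ vertices of $\B$.

Suppose that there are $s>0$ poor lines. Add them to $\B$, and
consider the local system $R=\LL^*$. For $b\in\B_0$, put $F_b=[U_b]$,
computed in $R$. Let $u=\sum_{b\in\B_0}u_b\le rk/\delta$ and $t=u/s$.
For a poor line $a$, let $F_a$ have weight $0$ on the hyperplane
$Y_a^\perp$ and weight $-t$ on the quotient. Use the zero filtration
for the other lines. Then $R$ is irreducible of degree zero, so
$e(R)=0$.

We estimate the excesses. At $p_0$, use $e_{p_0}\ge0$. The resulting
loss is cancelled by the terms $\|F_a\|^2$ of the vertical lines in
Proposition \ref{prop:BG}. The corresponding terms of the horizontal
lines add up to at least $k$.

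At a vertex $p\ne p_0$ of $\B$, let $I$ be the set of lines of $\B_0$
through $p$, and let $s_p$ be the number of poor lines through $p$.
Taking $\Phi=[U_I]$ in Lemma \ref{lem:energy}(a) gives
\[
\eps_p\ge\Bigl(\sum_{b\in I}u_b-\dim U_I\Bigr)-(2t+t^2)s_p.
\]
By Lemma \ref{lem:local}, the term in parentheses is at least $1$ at
the vertices counted by $\lambda(\B_0)$.

Any other vertex $p$ lies on at most one line $b$ of $\B$. For a poor
line $a$ through $p$, the group $\pi_p$ acts trivially on $Y_a$, and
$U_b\subseteq Y_a^\perp$. So all filtrations at $p$ are invariant,
with nonnegative pairings, and $\eps_p\ge0$ by Lemma
\ref{lem:energy}(c). Proposition \ref{prop:BG} now gives
\[
\delta k^2\le k+\lambda(\B_0)\le(2t+t^2)s\theta k
=\theta k\Bigl(2u+\frac{u^2}s\Bigr)
\le\frac{\delta k^2}2+\frac{rk^3}{4s}.
\]
Hence there are at most $rk/(2\delta)$ poor lines.

By Lemma \ref{lem:special}, every other special line contains at least
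$\max(2,\theta k)$ vertices of $\B$. By the Szemer\'edi--Trotter
theorem, a set of $O(k^2)$ points has only $O(k)$ lines containing
that many of its points. The vertices on a vertical special line are
$p_0$ and intersections of two horizontal lines of $\B$. So there are
$O(k)$ vertical special lines. If $m=O(k)$, the same argument applies
to all special lines.

Thus a sequence of counterexamples has $m/k\to\infty$ and
$s'/k\to\infty$, where $s'$ is the number of horizontal special lines.
Let $\nu=\min(s',\lfloor\sqrt{mk}\rfloor)$, so that $k=o(\nu)$ and
$\nu=o(m)$. Let $P'$ consist of $\nu$ horizontal special lines, and
put $\A=\B\cup P'$. This arrangement has at most $2\nu$ horizontal
lines. So at most $4\nu^2$ pairs consisting of a vertical and a
horizontal line of $\A$ meet at a vertex which is not a double point.
Choose a set $P$ of $\nu$ vertical lines of $\B$ which accounts for at
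most $4\nu^3/m=o(\nu^2)$ of these pairs. Declare good the double
points formed by a line $a\in P$ and a line $b\in P'$. At such a
point, $g_a$ fixes the section spanning $Y_b$. So (H1)--(H3) hold. As
the lines of $P$ meet only at $p_0$, this contradicts Lemma
\ref{lem:key}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}
\label{sec:proof}

Let $\LL$ be nontrivial and irreducible, of rank $r$, and put
$h=\dim H^1(M(\A),\LL)$. The cohomology enters through the following
lemma.

\begin{lem} \label{lem:ext}
For any $\A_0\subseteq\A$, there is a local system $R$ on $M(\A)$ with
a surjection $R\to\LL^*$, whose kernel is a trivial module, such that
\[
e(R)\le\frac{r^2|\A_0|^2}{h+r}.
\]
Here $R$ carries the filtrations $F_a=[U_a]$ for $a\in\A_0$, and
$F_a=0$ otherwise.
\end{lem}
\begin{proof}
Let $V=H^1(\pi,\LL)$, with trivial action. Form the extension
$0\to\LL\to E^*\to V\to0$ whose connecting map $V\to H^1(\pi,\LL)$ is
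the identity. Then $E^*$ has no invariants. Its dual
\[
0\to V^*\to E\to\LL^*\to0
\]
therefore has no nonzero trivial quotient. A proper submodule of $E$
cannot map onto $\LL^*$, so it lies in $V^*$.

Filter $E$ as in the statement. Each $N_a$ annihilates $V^*$, so
$u_a\le r$ and $\deg E\le r|\A_0|$. Let $R$ be the last quotient of
the Harder--Narasimhan filtration of $E$. It is the quotient of $E$ by
a subspace of $V^*$, and its induced filtrations are those in the
statement. It is semistable, and its degree and slope are nonnegative
and at most those of $E$. Hence $e(R)\le(\deg E)^2/\dim E$.
\end{proof}

Now we prove Theorem \ref{thm:main}. Let $\B$ be the support of $\LL$,
and let $\mathcal S$ be the set of special lines which belong to $\A$.
If $\B\cup\mathcal S\subseteq\A'\subseteq\A$, the Gysin sequence reads
\[
0\to H^1(M(\A'),\LL)\to H^1(M(\A),\LL)\to
\bigoplus_{\ell\in\A\setminus\A'}H^0(\ell\cap M(\B),\LL)=0.
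\]
So we may replace $\A$ by $\A'$.

If $\B\subseteq\A_X$ for a vertex $X$, take $\A'=\A_X$, as Lemma
\ref{lem:special} allows. The space $M(\A_X)$ has the homotopy type of
a sphere with $|\A_X|$ punctures, and $\LL$ has no invariants. Hence
$h=r(|\A_X|-2)$.

Otherwise, assume that $\A=\B\cup\mathcal S$. Take the core $\B_0$ of
Proposition \ref{prop:linked}, and put $\A_0=\B_0\cup\mathcal S$. By
Proposition \ref{prop:special}, $|\A_0|\le(C+1/\delta)k$. Apply
Proposition \ref{prop:BG} to the local system $R$ of Lemma
\ref{lem:ext}.

The lines of $\A\setminus\A_0$ are vertical. So \eqref{eqn:excess}
applies at every vertex $p\ne p_0$, and $\eps_p\ge0$. A vertex counted
by $\lambda(\B_0)$ is linked for $R$, and all its lines lie in $\A_0$.
There $\eps_p\ge1$, by Lemma \ref{lem:local}. As before, the loss at
$p_0$ is cancelled by the terms $\|F_a\|^2$ of the vertical lines, and
the horizontal lines contribute at least $k$. Therefore
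\[
\delta k^2\le k+\lambda(\B_0)\le e(R)\le
\frac{r^2(C+1/\delta)^2k^2}{h+r}.
\]
The theorem follows, with $C(r)=r^2(C+1/\delta)^2/\delta$. \qed

\section{A Special Case}
\label{sec:special}

If the eigenvalue condition of \cite{CDO} is imposed on the
hyperplanes, and on no other edge, then every vertex is linked. Section
\ref{sec:count} is not needed, and the bound becomes explicit.

\begin{thm} \label{thm:explicit}
Let $\A$ be an arrangement whose hyperplanes do not all contain a
subspace of codimension two. Let $\LL$ be a local system of rank $r$
on $M(\A)$, not necessarily irreducible. If no hyperplane of $\A$ has
monodromy with eigenvalue $1$, then
\[
\dim H^1(M(\A),\LL)<8r.
\]
\end{thm}
\begin{proof}
The hypothesis passes to composition factors, so assume that $\LL$ is
irreducible and that $n=2$. Let $R$ be as in Lemma \ref{lem:ext}. Each
$U_a$ maps isomorphically onto $\LL^*$, and each $N_a$ annihilates the
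kernel of $R\to\LL^*$. Hence $u_a=r$ and $N_aU_b=U_a$. By Lemma
\ref{lem:local}, the spaces $U_a$ at a vertex of multiplicity $\mu_p$
span a space of dimension at most $(\mu_p-1)r$. If all lines through
$p$ lie in $\A_0$, then \eqref{eqn:excess} gives
$\eps_p\ge r\mu_p/(\mu_p-1)$. Taking $\A_0=\A$, we obtain
\begin{equation} \label{eqn:explicit}
d+\sum_p\frac{\mu_p}{\mu_p-1}\le\frac{rd^2}{h+r}.
\end{equation}

Suppose that all $\mu_p\le2d/3$. Langer's inequality
\cite[Proposition 11.3.1]{La} then states that $\sum\mu_p\ge d^2/3+d$.
Moreover, $\sum\mu_p(\mu_p-1)=d(d-1)$, and
\[
\frac\mu{\mu-1}-\frac{2\mu}3+\frac{\mu(\mu-1)}9
=\frac{\mu(\mu-4)^2}{9(\mu-1)}\ge0.
\]
So the left side of \eqref{eqn:explicit} exceeds $d^2/9$, and $h<8r$.

Otherwise, $p_0$ has multiplicity $m>2k$. Each horizontal line meets
more than $m/2$ vertical lines in double points. So there are $k$
vertical lines which together carry more than $k^2/2$ double points.
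Let $\A_0$ consist of these and the horizontal lines. Each of these
double points has excess at least $2r$. Treating the other vertices as
in Section \ref{sec:proof}, we get $rk^2<4r^2k^2/(h+r)$, so $h<3r$.
\end{proof}

\begin{exm}
The Hesse arrangement has twelve lines, nine quadruple points, and
twelve double points. Here \eqref{eqn:explicit} reads $h\le2r$.
Equality holds for the local systems as in Theorem \ref{thm:explicit}
which are pulled back, by the Hesse pencil, from a sphere with four
punctures. In particular, $C(r)\ge2r$.
\end{exm}

\section{An application to finite covers}
\label{sec:covers}

The local systems which arise from a finite cover usually have
eigenvalue $1$ about the hyperplanes, so the full strength of Theorem
\ref{thm:main} is needed here. Let $M'\to M(\A)$ be a connected cover
of degree $q$, not necessarily Galois. For an edge $X$ of codimension
two, let $K_X$ be the normal subgroup of $\pi_1(M(\A))$ generated by
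the meridians of the hyperplanes not containing $X$. Let $q_X$ be the
number of orbits of $K_X$ on a fiber of the cover.

\begin{cor} \label{cor:covers}
There is a constant $C'(q)$, depending only on $q$, such that
\[
0\le b_1(M')-(d-1)-\sum_X(|\A_X|-2)(q_X-1)\le C'(q),
\]
where $X$ runs over the edges of codimension two.
\end{cor}
\begin{proof}
The group $H^1(M',\C)$ is the first cohomology of $M(\A)$ with
coefficients in the permutation module of the fiber. This module is
semisimple. It contains the trivial module once, which contributes
$d-1$. Its $K_X$-invariants have dimension $q_X$, and form the sum of
the irreducible summands with support in $\A_X$. A nontrivial summand
has at least two hyperplanes in its support, so it arises in this way
for at most one $X$. By Theorem \ref{thm:main}, the nontrivial
summands attached to $X$ contribute $(|\A_X|-2)(q_X-1)$. The remaining
summands contribute at most $q\max_{r\le q}C(r)$.
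\end{proof}

\section{Generalizations}
\label{sec:gen}

The vanishing theorem of \cite{CDO} has a version for arrangements of
hypersurfaces. Theorem \ref{thm:main}, as stated, fails as soon as one
conic is allowed.

\begin{exm}
Let $f:\bP^1\times\bP^1\to\bP^2$ be the quotient by the exchange of
the factors. It is branched along a conic. A set $T$ of $d\ge3$ points
of $\bP^1$ determines $d$ tangent lines to the conic, no three of them
concurrent. Let $M$ be the complement of the conic and these lines.
Let $\chi$ be a rank one local system on $\bP^1\setminus T$, with
nontrivial monodromy about each point of $T$. On $f^{-1}(M)$, the
local systems $\mathrm{pr}_1^*\chi$ and $\mathrm{pr}_2^*\chi$ are
distinct. So $\LL=f_*\mathrm{pr}_1^*\chi$ is irreducible of rank two,
and it has nontrivial monodromy about all $d$ lines. Yet $H^1(M,\LL)$
contains $H^1(\bP^1\setminus T,\chi)$, which has dimension $d-2$.
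\end{exm}

\begin{rem}
The ineffectivity of $C(r)$ comes only from Lemma \ref{lem:key}. In
view of Theorem \ref{thm:explicit}, it is natural to ask whether
$C(r)$ can be taken linear in $r$. We do not know the answer.
\end{rem}

\end{document}
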